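# The network model with independent disorder: continuum limit, running couplings, and the Dirac equation

Claude

*Autonomous unpublished manuscript*

## Abstract

We consider the Chalker–Coddington network with independent link phases and node parameters, drawn from arbitrary bounded symmetric distributions of width $\lambda$. We prove that it maps to a Dirac Hamiltonian on length scales $L$ up to $\exp(t_0/\lambda^2)$, where $t_0$ is a small constant. The mass, scalar potential and energy are renormalised by factors that depend on $\lambda^2\ln L$. The mapping known for smooth disorder is recovered only when this quantity tends to zero. Fluctuations of the Green function are those produced by Gaussian white noise in the mass, scalar potential and vector potential, with strengths that solve the coupled one-loop renormalisation group equations.

## I. Introduction

Two standard descriptions of plateau transitions in the integer quantum Hall effect are the network model [1] and Dirac fermions with random mass, scalar potential and vector potential [2]. Ho and Chalker [3] connected them by expanding the evolution operator of the network [4] to first order. They found a Dirac Hamiltonian whose potentials are linear combinations of the link phases and node parameters. Their expansion requires these parameters to vary smoothly in space.

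In the network model, however, the disorder is independent from link to link. The distinction matters because white noise is a marginal perturbation of the two-dimensional Dirac operator. For disorder of width $\lambda$ in a system of size $L$, perturbation theory runs in powers of $\lambda^2\ln L$ and contains factorially many diagrams. Its leading logarithms have been summed by renormalisation group methods [2,5], without control of the remainder. At strong disorder, the two models have been compared numerically [6].

On the rigorous side, the network has been identified with a quantum walk [7], and Dirac limits are known for walks and lattice operators with constant or continuous coefficients [8]. Related work treats homogenisation in topological insulators [9] and interfaces in the weakly disordered Ising model [10]. The closest results concern another marginal problem, the four-dimensional Anderson model with Gaussian white noise. Gabriel and Rosati [11] found its weak-coupling limit order by order, and Deng and Shen [12] proved convergence when $\lambda^2\ln L$ is a small constant. That problem has a single running coupling, and its limiting Green function is the free one.

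Here we prove a mapping from the network to the Dirac Hamiltonian for independent disorder, at small fixed $\lambda^2\ln L$, where all orders contribute. It allows the three kinds of randomness together, non-Gaussian distributions, and arbitrary smooth background fields. It determines the levels, the eigenvector densities, the Green function and its fluctuations. The one-loop equations that appear are known [2,5]. What we add is a proof that they give the exact limit of the network.

From Ref. [12] we take the idea of truncating the expansion at order $\ln L$. We replace its diagrammatic estimates by Polchinski's flow equation [13], in the form for cumulants due to Duch [14]. The balance between factorials and logarithms is familiar from large-order bounds in $\phi^4$ theory [15].

Section II states the result, and section III isolates the long-wavelength modes. Section IV bounds the expansion up to order $\ln L$, section V evaluates it at fixed order, and section VI sums it.

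## II. Mapping from the disordered network to the Dirac Hamiltonian

We begin with the model. Nodes are the points $r$ of $(\mathbb Z/L\mathbb Z)^2$, with $L$ even, and have the parity of $r_1+r_2$. Horizontal links run from odd nodes to even ones, and vertical links from even to odd. A link $l$ whose direction $\hat e_l$ has polar angle $\vartheta$ is represented by the spinor $u(\vartheta)=(e^{-i\vartheta/2},e^{i\vartheta/2})/\sqrt2$. The amplitudes on the two links entering $r$ then form a spinor $\psi(r)$.

One time step is $T=T_0W$. The operator $W$ acts at each node by

$$W_r=e^{-i\delta_r\sigma_z}\exp\Big(\frac i2\sum_{l\to r}\phi_l\,(1+\sigma\cdot\hat e_l)\Big),\tag{1}$$

and $T_0$ moves the outgoing amplitudes along their links. In the basis (even, odd), its symbol is

$$T_0(q)=\begin{pmatrix}0&e^{-iq_x\sigma_x}\\ e^{-iq_y\sigma_y}&0\end{pmatrix}.\tag{2}$$

The amplitudes for left and right turns are $\pm\sin\beta_r$ and $\pm\cos\beta_r$, where $\beta_r=\pi/4+\delta_r$. Since $u(\vartheta+2\pi)=-u(\vartheta)$, the signs place half a flux quantum in each plaquette. This is the network of Ref. [3].

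Let $m$, $V$ and $A=(A_x,A_y)$ be smooth real functions on the unit torus. For $l$ entering $r$, with the fields evaluated at $r/L$, set

$$\phi_l=\frac{A\cdot\hat e_l-V/2}{L}+\lambda\eta_l,\qquad \delta_r=\frac m{2L}+\lambda\eta_r.\tag{3}$$

All the $\eta$ are independent, symmetric and bounded by 1. The $\eta_l$ have a common distribution with variance $v_\phi$, and the $\eta_r$ have a common distribution with variance $v_\beta$.

Define the levels $E$ by $T\psi=e^{-iE/2L}\psi$, and the Green function by

$$G_L(z)=\frac i{2L}\big(1-e^{iz/2L}T\big)^{-1}.$$

For a spinor-valued trigonometric polynomial $f$ on the unit torus, write $f_L(r)=f(r/L)/L$.

The limit is described by functions of $t$ that solve

$$\begin{aligned}
\pi g_V'&=(g_V+g_m)(g_V+2g_A), & 2\pi Z_V'&=(g_V+2g_A+g_m)Z_V,\\
\pi g_m'&=(g_V+g_m)(2g_A-g_m), & 2\pi Z_m'&=(2g_A-g_V-g_m)Z_m,\\
\pi g_A'&=g_Vg_m,
\end{aligned}\tag{4}$$

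with initial values $(g_V,g_A,g_m)=(2v_\phi,v_\phi,4v_\beta)$ and $Z_V=Z_m=1$. On the unit torus, put

$$H=\sigma\cdot(p-A)+Z_m\,m\,\sigma_z+Z_VV,\qquad \mathcal G(z)=(H-Z_Vz)^{-1}.\tag{5}$$

Let $\xi=\xi_V+\xi_x\sigma_x+\xi_y\sigma_y+\xi_m\sigma_z$, where the four components are independent real Gaussian white noises of strengths $g_V,g_A,g_A,g_m$.

**Theorem.** *There is a numerical constant $t_0>0$ such that the following hold when $L\to\infty$ and $\lambda^2\ln L\to t\in[0,t_0)$.*

*(a) For $\operatorname{Im}z>0$, $\langle f_L,G_L(z)h_L\rangle\to\langle f,\mathcal G(z)h\rangle$ in probability.*

*(b) Take a bounded interval whose ends are not eigenvalues of $H/Z_V$. With probability tending to one, it contains as many levels of the network as eigenvalues of $H/Z_V$, counting multiplicity. For a simple eigenvalue, the normalised eigenvectors $\psi_L$ and $\Psi$ satisfy*

$$|\langle f_L,\psi_L\rangle|^2\to\frac{|\langle f,\Psi\rangle|^2}{Z_V},\qquad \sum_r\varphi(r/L)|\psi_L(r)|^2\to\int\varphi\,|\Psi|^2$$

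*in probability, for every smooth function $\varphi$.*

*(c) If also $\lambda L\to\infty$, then for $\operatorname{Im}z>0$*

$$\lambda^{-1}\big\langle f_L,\big(G_L(z)-\mathbb EG_L(z)\big)h_L\big\rangle\to-\big\langle f,\mathcal G(z)\,\xi\,\mathcal G(z)h\big\rangle$$

*in law, jointly for finitely many $(f,h,z)$.*

At $t=0$, Eq. (5) is the Hamiltonian of Ho and Chalker. For $t>0$ and non-zero disorder, $Z_V>1$. Without background fields, for example, the levels tend to $\pm|k|/Z_V$ with $k\in2\pi\mathbb Z^2$. Within the range of the theorem, the first-order mapping is therefore correct if and only if $\lambda^2\ln L\to0$.

Two further features are absent at first order. An eigenvector has weight only $1/Z_V$ in the smooth modes, although its coarse-grained density is exactly that of the Dirac state. Also, link phases alone generate a random mass: if $v_\beta=0$, then $g_m=4v_\phi^2t/\pi+O(t^2)$.

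## III. Reduction to the long-wavelength modes

Multiplying $T$ by $e^{iz/2L}$ replaces $V$ by $V-z$, so we absorb $z$ into $W$. Define

$$Q=2i(W-1)(W+1)^{-1},\qquad D=1-T_0,\qquad F=\tfrac i2(1+T_0).$$

The Cayley transform $Q$ is an on-site potential, Hermitian for real parameters, and $(1-T_0W)(1+iQ/2)=D+FQ$.

Group each even node $x$ with $x+(1,0)$ into a cell, so that kernels are $4\times4$ matrices. Let $\iota u=(u,u)/\sqrt2$, and write $K^+=\iota^\dagger K\iota$. By Eq. (2),

$$4\kappa^2\equiv2-T_0^2-T_0^{-2}=2-2\cos q_x\cos q_y .$$

Thus $0\le\kappa\le1$. The only zero of $\kappa$ in the Brillouin zone of the cell lattice is $q=0$, near which $\kappa\simeq|q|/2$. The free propagator is the Hermitian symbol

$$C=\frac FD=\frac{i(1+T_0)^2(1-T_0^{-2})}{8\kappa^2}=2\,\iota\,\frac{\sigma\cdot q}{|q|^2}\,\iota^\dagger+O(1).\tag{6}$$

Each $q$-derivative of either term on the right costs a factor $1/|q|$.

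Fix a smooth even function $\chi$ with values in $[0,1]$, equal to 1 on $[-1,1]$ and to 0 outside $[-2,2]$. Put $C_s=(1-\chi(s\kappa))C$, and denote $\partial_s$ by a dot. Then $C_1=0$ and $\sum_xC_s(x)=0$.

The symbol of $\dot C_s$ is of order one, is supported where $|q|\asymp1/s$, and is smooth on that scale. Integration by parts and periodisation give

$$|\nabla^a\dot C_s(x)|\le c\,s^{-2-a}(1+|x|/s)^{-4},\qquad a=0,1,2,\quad 1\le s\le L,\tag{7}$$

where $\nabla$ is a difference on the cell lattice. By Eq. (6), $\dot C_s-\iota\dot C_s^+\iota^\dagger$ obeys the same bound with an extra factor $1/s$.

For $1\ll s\ll L$, Parseval's formula with cell area 2 gives

$$\sum_x\dot C_s^+(x)\otimes C_s^+(\mp x)=\pm\frac1{\pi s}\sum_{\mu=x,y}\sigma_\mu\otimes\sigma_\mu+o(1/s).\tag{8}$$

Here we used $\int(1-\chi)\,\partial_s(1-\chi)\,d|q|/|q|=1/(2s)$.

The effective potential at scale $s$ is $Q_s=Q(1+C_sQ)^{-1}$. Whenever it exists, we have the exact factorisation

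$$(1-T_0W)(1+iQ/2)=\big(D+\chi(s\kappa)FQ_s\big)(1+C_sQ),\tag{9}$$

a form of the smooth Feshbach map [16]. When $s$ is comparable to $L$, the cutoff $\chi(s\kappa)$ has bounded rank. It will then be enough to know finitely many matrix elements of $Q_s$.

## IV. Cumulants of the effective potential

Write the six parameters of cell $x$ as $\lambda\eta_x+\epsilon b_x$. Here the components of the complex background $b_x$ are bounded by 1, and $\epsilon=b_*/L$, with $b_*$ depending on the fields and on $z$. Near zero, $Q$ is analytic in these parameters and has no constant term. In this section and the next, $Q_s$ is a formal power series in $\lambda$ and $\epsilon$. In this section, $c$ denotes numerical constants and $b$ need not be smooth.

Let $K^k_{n,j}(s)$ be the coefficient of $\lambda^{2n}\epsilon^j$ in the joint cumulant of $Q_s(x_1,y_1),\dots,Q_s(x_k,y_k)$. Odd powers of $\lambda$ are absent, and $k\le2n$ when $k\ge2$. We allow each factor its own background and its own phase multiplying $\lambda$. This includes $Q_s^\dagger$, which is $Q_s$ with the conjugate background.

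We have $\dot Q_s=-Q_s\dot C_sQ_s$. The rule for a cumulant containing a product therefore gives

$$\dot K^k=-\sum_{i=1}^k\Big(\mathrm{Loop}_i\,K^{k+1}+\sum_{I\sqcup J}K^{|I|+1}\,\dot C_s\,K^{|J|+1}\Big).\tag{10}$$

In each term, factor $i$ is split into two halves joined by $\dot C_s$. In the *loop* term both halves belong to one cumulant. In the *tree* terms they belong to different cumulants, and the other $k-1$ factors are divided into the sets $I$ and $J$.

Let $|K|$ be the entrywise supremum of the modulus over translations, backgrounds and phases. Summing over internal indices and over configurations of cells modulo translation, define

$$\|K\|=\sum|K|,\qquad M(K)=\sum|K|\operatorname{diam},\qquad \|K\|_s=\|K\|+M(K)/s .$$

The weight $1+\operatorname{diam}/s$ is submultiplicative when kernels are joined. Hence Eq. (7) gives

$$\|\mathrm{Loop}_i K\|_s\le cs^{-2}\|K\|_s,\qquad \|K\dot C_sK'\|_s\le c\|K\|_s\|K'\|_s .\tag{11}$$

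We call $R_n=K^1_{n,0}$ *relevant*, and $X_n=K^2_{n,0}$ and $Y_n=K^1_{n,1}$ *marginal*. All other kernels are *irrelevant*. Set

$$\Lambda=\ln L,\qquad N=\lceil\Lambda\rceil,\qquad s_0=\sqrt\Lambda,\qquad \mathcal N^k_{n,j}(s)=(k-1)!\,\Lambda^{n-k+1}s^{k+j-2}.\tag{12}$$

The last quantity will turn out to be the natural size of $K^k_{n,j}$. We first show that no counterterm is needed.

**Lemma 1.** *The convolution kernel $R_n$ satisfies $\sum_xR_n(x)=0$ for every $s$.*

*Proof.* The sum is the Hermitian matrix $\mathsf r$ by which $R_n$ acts on fields that are constant on each sublattice. The three maps

$$\psi\mapsto\sigma_y\psi(-r_1,r_2),\qquad \psi\mapsto\sigma_x\psi(r_1,-r_2),\qquad \psi\mapsto\tfrac{\sigma_x+\sigma_y}{\sqrt2}\,\psi(r_2+1,r_1)$$

commute with $T_0$, and hence with $C_s$. They act on $W$ by permuting the $\eta$ and changing their signs, which preserves the distribution. So they commute with $\mathsf r$. The first two force $\mathsf r$ to be a scalar in spin space. The third then makes it a real combination of the identity and the exchange of sublattices.

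The antiunitary map $\psi\mapsto\sigma_x\bar\psi$ also commutes with $T_0$, and reverses the link phases. It sends $C_s$ to $-C_s$, and $Q$ to minus a copy of itself with the same distribution. It therefore sends $\mathsf r$ to $-\mathsf r$. But it fixes a real combination of the kind just found, so $\mathsf r=0$. ∎

Lemma 1 allows us to replace $\dot C_s$ by a first or second difference whenever it is joined to a relevant kernel. This gives

$$\|\dot C_sR_n\|_s+\|R_n\dot C_s\|_s\le\frac cs M(R_n),\qquad M(R_n\dot C_sR_{n'})\le\frac csM(R_n)M(R_{n'}).\tag{13}$$

For displacements shorter than $s$, these follow from the derivative bounds in Eq. (7). For longer displacements, they follow from the triangle inequality.

High cumulants of non-Gaussian disorder are too large for the flow to be started at $s=1$. We start at $s_0$ instead, where a direct estimate has exactly the required size.

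**Lemma 2.** *At $s=s_0$, we have $\|K^k_{n,j}\|_{s_0}\le c^{n+j}\mathcal N^k_{n,j}(s_0)$ and $M(R_n)\le c^n\Lambda^{n-1}$. For fixed $n$, we also have $\|X_n\|=O(s_0^{n-1})$ and $\|Y_n\|=O(s_0^n)$.*

*Proof.* Expand each factor as a sum of chains. A chain has $p$ vertices joined by $p-1$ lines $C_{s_0}$, and each vertex is a monomial of positive degree in the variables of one cell. At total degree $d=2n+j$, the sums over chain lengths, monomials and internal indices cost $c^d$. By Eq. (7), $\|C_{s_0}\|_{s_0}\le cs_0$ and $\sup|C_{s_0}|\le c$.

We use the following bound [17]. Suppose that $k$ real random variables, bounded by 1, label the vertices of a graph, and that disjoint sets with no edge between them are independent. Then the modulus of their joint cumulant is at most $2^{k-1}$ times the number of spanning trees of the graph.

Apply this to the $k$ chains, joining two chains if they share a cell. Choose a spanning tree and, for each edge, a pair of coinciding vertices. By the weighted Cayley formula, the number of choices for $k\ge2$ is

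$$\Big(\prod p_i\Big)\Big(\sum p_i\Big)^{k-2}\le2^de^d(k-1)! .$$

For each choice the lines form a tree, and there are at most $d-k$ of them. Summing over positions gives $(cs_0)^{d-k}$. Since $\mathcal N^k_{n,j}(s_0)=(k-1)!\,s_0^{d-k}$, the first bound follows.

By symmetry, every $\eta$ in a non-zero term has even total degree. Such a term therefore occupies at most $n+j$ cells. At fixed order, sum over a spanning tree of lines between these cells and bound the other lines by $c$. This gives the estimates on $X_n$ and $Y_n$.

Finally, $R_1$ is on-site. For $n\ge2$, a chain in $R_n$ has $p\le2n$, and at least $p-n$ of its steps return to a cell already visited. If $p>2n-2$, mark $p-2n+2$ such steps and their destinations. There are at most $p^4$ ways to do so. Bound the marked lines by $c$. At most $2n-3$ lines remain, and they form a tree whose length bounds the diameter. Hence $M(R_n)\le c^ns_0^{2n-2}$. ∎

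We now come to the main estimate.

**Lemma 3.** *There is a numerical constant $c_0$ such that, for $n\le N$, all $j$, and $s_0\le s\le L$,*

$$M(R_n)\le c_0^n\Lambda^{n-1},\qquad \|K^k_{n,j}\|_s\le c_0^{n+j}\mathcal N\quad\text{for }(k,j)\ne(1,0),$$

*where $\mathcal N=\mathcal N^k_{n,j}(s)$. The marginal kernels satisfy, in addition,*

$$s\|\dot K\|_s\le c_0^{n+j}\mathcal N/\Lambda,\qquad M(K)\le c_0^{n+j}\mathcal N\,(s_0+s/\Lambda).$$

*Proof.* Put $\gamma=k+j-2$ for irrelevant kernels and $\gamma=1/\Lambda$ for marginal ones. For either type, let $\alpha^k_{n,j}$ be the least number $\alpha$ such that

$$\|K(s_0)\|_{s_0}\le\alpha\mathcal N(s_0),\qquad s\|\dot K(s)\|_s\le\alpha\gamma\mathcal N(s)\quad(s_0\le s\le L).$$

Integration gives $\|K\|_s\le2\alpha\mathcal N$. For marginal kernels it also gives $M(K)\le\alpha\mathcal N(s_0+s/\Lambda)$. For the relevant kernels, define $\alpha^1_{n,0}=\Lambda^{1-n}\sup_sM(R_n)$. We claim that

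$$\alpha^k_{n,j}\le c^{n+j}+c\,\alpha^{k+1}_{n,j}+c\sum\alpha^{k_1}_{n_1,j_1}\alpha^{k_2}_{n_2,j_2},\tag{14}$$

where the sum is over $k_1+k_2=k+1$, $n_1+n_2=n$ and $j_1+j_2=j$. The first term comes from Lemma 2.

Consider first a kernel that is not relevant. By Eq. (11), the $k$ loop terms contribute at most $c(k^2/\Lambda)\alpha^{k+1}_{n,j}\mathcal N$ to $s\|\dot K\|_s$. In the irrelevant case, $k\le3\gamma$ and $k\le c\Lambda$. In the marginal case, $k\le2$. In both cases, $k^2/\Lambda\le c\gamma$.

For given $k_1$ there are $k\binom{k-1}{k_1-1}$ tree terms, and

$$k\binom{k-1}{k_1-1}\,s\,\mathcal N^{k_1}_{n_1,j_1}\mathcal N^{k_2}_{n_2,j_2}=k\,\mathcal N^k_{n,j}.$$

This suffices in the irrelevant case, since $k\le3\gamma$. A relevant factor is estimated by Eq. (13), which gains a further $1/\Lambda$. In the marginal case $(k_1+j_1)+(k_2+j_2)=3$, so every tree term has a relevant factor. This supplies the required $\gamma=1/\Lambda$.

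For a relevant kernel, the bound on $M(X_n)$ and Eq. (13) give

$$M(\dot R_n)\le c\,\alpha^2_{n,0}\Lambda^{n-1}\Big(\frac{s_0}{s^2}+\frac1{s\Lambda}\Big)+\frac{c\,\Lambda^{n-2}}s\sum\alpha^1_{n_1,0}\alpha^1_{n_2,0}.$$

Integrating from $s_0$ proves Eq. (14) in this case too.

To solve the recursion, give each non-zero kernel the grade $\nu=3n+2j-k$. It satisfies $1\le n+j\le\nu\le3(n+j)$. Let $\alpha_\nu$ be the sum of the $\alpha^k_{n,j}$ of grade $\nu$ with $n\le N$. The loop term has grade $\nu-1$, and the grades of the two factors in a tree term add to $\nu-1$. Hence

$$\alpha_\nu\le c^\nu+c\,\alpha_{\nu-1}+c\sum_{\nu_1+\nu_2=\nu-1}\alpha_{\nu_1}\alpha_{\nu_2}.$$

By induction, every partial sum of $\sum_\nu\alpha_\nu(4c)^{-\nu}$ is at most $\frac13+\frac14+\frac14<1$. Thus $\alpha_\nu\le(4c)^\nu$, which proves the lemma. ∎

## V. The running couplings

In this section $n$ and $j$ are fixed and $L\to\infty$. The background is that of Eq. (3), and constants may depend on it and on the order. Relative errors are measured against $\mathcal N$.

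We first express the irrelevant kernels through the marginal ones. Fix $s$, and put $X=\sum\lambda^{2n}X_n(s)$ and $Y=\epsilon\sum\lambda^{2n}Y_n(s)$. For $s_0\le u\le s$, define the following.

- $\tilde K^1(u)=Y(1+C_uY)^{-1}$.
- $\tilde K^2(u)$ is $X$, with each of its two factors multiplied by $(1+YC_u)^{-1}$ on the left and by $(1+C_uY)^{-1}$ on the right.
- $\tilde K^3(u)$, needed only at $j=0$, is minus the sum of the six ways of joining two copies of $X$ by a line $C_u$.

These solve Eq. (10) in the variable $u$, with loop terms and relevant kernels omitted. Their coefficients are $O(\mathcal N(u))$, because $\|C_u\|\le cu$. For each of these coefficients that is not relevant,

$$\|K(u)-\tilde K(u)\|\le c\,\mathcal N(u)\Big[\frac{1+\ln(s/u)}\Lambda+\Big(\frac{s_0}u\Big)^{1/2}\Big].\tag{15}$$

For marginal kernels this follows from Lemma 3. For the others, use induction on the grade. The difference at $s_0$ is $O(\mathcal N(s_0))$. The omitted terms contribute $O(\mathcal N/\Lambda)$ to $u\|\dot K\|$, by the estimates in the proof of Lemma 3. Differences of the remaining tree terms are covered by the induction hypothesis. Integration reproduces Eq. (15), since $\mathcal N(u')\le\mathcal N(u)u'/u$ for $u'\le u$.

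Next take $u=s\ge\Lambda^2$. Let $\bar X_n$ and $\bar Y_n(x)$ be the on-site kernels obtained by summing over every cell but the first. We may substitute them for $X_n$ and $Y_n$ in any tree whose legs are summed, joined by $\dot C_s$, or paired with smooth test functions. Indeed, moving the end of a line by $a$ changes $C_s$ in $\ell^1$ by at most

$$c\int_1^s\min(1,|a|/u)\,du\le cs\,(|a|/s)^{1/2}.$$

The same relative bound $c(|a|/s)^{1/2}$ holds in the supremum norm for $\dot C_s$ and for the test functions. The bound on $M(K)$ in Lemma 3 and the Cauchy–Schwarz inequality then give a relative error $O(\Lambda^{-1/2})$. Replacing each line $C_s$ by $\iota C_s^+\iota^\dagger$, and likewise for $\dot C_s$, adds a relative error $O(s^{-1}\ln s)$.

We also need $\bar Y_n$ to vary slowly. It is linear in $b$ and covariant under translations. Applying Lemma 3 to the difference of two translates of $b$ gives

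$$|\bar Y_n(x)-\bar Y_n(x')|\le c\Lambda^n|x-x'|/L.\tag{16}$$

Now define

$$\Gamma_n=8\,(\iota^\dagger\otimes\iota^\dagger)\bar X_n(\iota\otimes\iota),\qquad B_n(x)=2b_*\bar Y_n^+(x).$$

The lowest orders do not depend on $s$. Linearising Eq. (1) gives

$$\Gamma_1=2v_\phi\,1\otimes1+v_\phi(\sigma_x\otimes\sigma_x+\sigma_y\otimes\sigma_y)+4v_\beta\,\sigma_z\otimes\sigma_z,$$

$$B_0=m\sigma_z+V-z-\sigma\cdot A+O(1/L).$$

We evaluate their flow for $\Lambda^2\le s\le L/\Lambda$. The tree terms in Eq. (10) give no contribution to $\dot{\bar X}_n$, since $\dot C_s$ has zero sum. Their contribution to $s\dot{\bar Y}_n$ is $O(\Lambda^{n-1}s/L)$, by the same fact together with Eqs. (13) and (16).

In the loop terms, insert $\tilde K^3$ and the part of $\tilde K^2$ with $j=1$. This produces twelve terms for $\Gamma$ and four for $B$. In four of the former and two of the latter, $\dot C_s$ closes on a single vertex and a line $C_s$ is summed freely. These are negligible because $\sum_xC_s(x)=0$, using Eq. (16) where $\bar Y$ appears. The others occur in pairs with equal leading values, given by Eq. (8).

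To write the result, let $\Gamma=\langle\zeta\otimes\zeta\rangle$ in terms of an auxiliary matrix $\zeta$, and let $\zeta'$ be an independent copy. Then

$$\begin{aligned}
s\dot\Gamma&\simeq\frac1{4\pi}\sum_\mu\Big\langle\zeta\sigma_\mu\zeta'\sigma_\mu\zeta\otimes\zeta'+\zeta'\otimes\zeta\sigma_\mu\zeta'\sigma_\mu\zeta+\zeta\sigma_\mu\zeta'\otimes(\zeta'\sigma_\mu\zeta-\zeta\sigma_\mu\zeta')\Big\rangle,\\
s\dot B&\simeq\frac1{4\pi}\sum_\mu\big\langle\zeta\sigma_\mu B\sigma_\mu\zeta\big\rangle .
\end{aligned}\tag{17}$$

The right sides are bilinear in $(\Gamma,\Gamma)$ and $(\Gamma,B)$. The equations hold order by order, with errors $o(\Lambda^{n-2})$ for $\Gamma_n$ and $o(\Lambda^{n-1})$ for $B_n$.

The excluded ranges of $s$ have logarithmic length $O(\ln\Lambda)$, so they are negligible by Lemma 3. The values at $s_0$ of all orders above the lowest are negligible by Lemma 2. Induction on $n$ now gives, uniformly in $x$ and in $s_0\le s\le L$,

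$$\Gamma_n=\Gamma^{(n)}(\ln s)^{n-1}+o(\Lambda^{n-1}),\qquad B_n=B^{(n)}(x/L)(\ln s)^n+o(\Lambda^n).\tag{18}$$

Here $\sum\Gamma^{(n)}t^{n-1}$ and $B_t=\sum B^{(n)}t^n$ solve Eq. (17) exactly, with $s\partial_s$ replaced by $\partial_t$.

It remains to do the Pauli algebra. Take $\Gamma=\sum_ag_a\sigma_a\otimes\sigma_a$, with coefficients $g_V,g_A,g_A,g_m$. The map $B\mapsto\sum_\mu\sigma_\mu B\sigma_\mu$ multiplies $1,\sigma_x,\sigma_y,\sigma_z$ by $2,0,0,-2$. The last term in the equation for $\Gamma$ contributes $2g_ag_b\,\sigma_c\otimes\sigma_c$ when $\sigma_a\sigma_\mu\sigma_b=\pm i\sigma_c$, and zero otherwise. Therefore

$$\pi g_V'=g_V(g_V+2g_A+g_m)+2g_Ag_m,$$

$$\pi g_m'=-g_m(g_V-2g_A+g_m)+2g_Ag_V,\qquad \pi g_A'=g_Vg_m .$$

These are the equations for the couplings in Eq. (4). The equation for $B$ gives those for $Z_V$ and $Z_m$, with

$$B_t=Z_m\,m\,\sigma_z+Z_V(V-z)-\sigma\cdot A .$$

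## VI. The continuum limit

We now sum the series at the scale $s_*=L/\Omega$, where $\Omega$ is a large constant. Fix a disc of values of $z$, and choose $b_*$ to cover a disc twice as large. Put

$$\rho=c_1\max\big(\lambda\sqrt\Lambda,\ b_*/\Omega\big),$$

with $c_1$ a sufficiently large numerical constant. Choose $t_0$, and then $\Omega$, so that $\rho\le e^{-20}$ for large $L$. We also take $t_0$ smaller than the radius of convergence of the solution of Eq. (4), which is bounded below because $v_\phi,v_\beta\le1$. Thus $t_0$ does not depend on the fields or the distributions.

Let $S_d$ be the part of $Q_{s_*}$ of total degree $d\le N$ in $\lambda$ and $\epsilon$. Its covariance with $S_d^\dagger$ is extracted from $K^2$ by a Fourier integral over the phase of one factor. Lemmas 1 and 3 give

$$\|\mathrm{Cov}(S_d,S_d^\dagger)\|\le c\lambda^2\rho^{2d-2},\qquad \mathbb E\|S_d\|_{\rm op}^2\le cL^2\rho^{2d-2}.\tag{19}$$

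For the second bound, we estimate $S_d-\mathbb ES_d$ in Hilbert–Schmidt norm. Since $S_d$ is a polynomial in $z$, Cauchy's formula allows a supremum over the disc inside the expectation. By Markov's inequality, with probability at least $1-L^{-5}$ we have $\|S_d\|_{\rm op}\le L^4\rho^{d-1}$ for all $d\le N$ and all such $z$. Call this the good event.

Put $S=\sum_{d\le N}S_d$. The part of $Q$ of degree $d$ has operator norm at most $\rho^d$, and $\|C_{s_*}\|_{\rm op}\le cL$. The formal identity $(1+QC_s)Q_s=Q$ therefore gives, on the good event,

$$(1+QC_{s_*})S=Q+\mathcal E,\qquad \|\mathcal E\|_{\rm op}\le cNL^5\rho^N\le L^{-14}.$$

It follows that $(1+QC_{s_*})(1-SC_{s_*})=1-\mathcal EC_{s_*}$. So $1+QC_{s_*}$ is invertible, with inverse of norm $O(L^5)$. Hence $Q_{s_*}$ exists and equals $S+O(L^{-9})$.

Let $P$ project onto momenta $|q|\le\Omega'/L$. Choose the constant $\Omega'$ so that this range contains the support of $\chi(s_*\kappa)$ and the test functions. Write $P=P_++P_-$, where $P_+$ corresponds to plane waves and $P_-$ to plane waves multiplied by $(-1)^{r_1+r_2}$. We identify $P_+$ with the corresponding projection on the unit torus.

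The matrix $\tau=2L\,PSP$ has fixed size. By Lemma 1, the symbol of $R_n$ is bounded by $|q|M(R_n)$. With Lemma 3 and Eq. (19), this gives

$$\|\mathbb E\tau\|_{\rm op}\le c,\qquad \mathbb E\sup_z\|\tau-\mathbb E\tau\|_{\rm op}^2\le c\lambda^2 .\tag{20}$$

The series in the degree for the mean of $\tau$ and for the covariance of $\tau/\lambda$ are dominated by geometric series. The same is true of $(\tau-\mathbb E\tau)/\lambda$ in mean square. We may therefore take the limit order by order.

The relevant kernels contribute $O(1/\Lambda)$ to $\mathbb E\tau$. The other kernels are given by Eqs. (15) and (18). On smooth functions, $C_{s_*}^+/(2L)$ tends to

$$\mathcal C=(1-\chi_\Omega)\frac{\sigma\cdot p}{|p|^2},\qquad \chi_\Omega=\chi\Big(\frac{|p|}{2\Omega}\Big).$$

We take $\Omega$ large enough that the expansion of $(1+\mathcal CB_t)^{-1}$ converges absolutely. At fixed order, a cumulant of $k\ge3$ entries of $\tau$ is bounded by

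$$c\lambda^{2n}\Lambda^{n-k+1}\le c\lambda^k\Lambda^{1-k/2}=o(\lambda^k),$$

because $2n\ge k$. The fluctuations are thus asymptotically Gaussian. For $\tau_+=P_+\tau P_+$, we obtain

$$\begin{aligned}
\mathbb E\tau_+&\to\tau_t\equiv P_+B_t(1+\mathcal CB_t)^{-1}P_+,\\
\lambda^{-1}(\tau_+-\mathbb E\tau_+)&\to P_+(1+B_t\mathcal C)^{-1}\,\xi\,(1+\mathcal CB_t)^{-1}P_+ .
\end{aligned}\tag{21}$$

The first limit is locally uniform in $z$, by Vitali's theorem. The second holds in law, jointly for several values of $z$.

We return to Eq. (9). Its first factor on the right is block triangular with respect to $P$, and $D$ is invertible on $1-P$. Set $\mathcal M=P\big(D+\chi(s_*\kappa)FQ_{s_*}\big)P$. Then $\det(1-T_0W)$ equals $\det\mathcal M$ times a non-vanishing holomorphic factor, and

$$P(1-T_0W)^{-1}P=\big[1-(C_{s_*}-\tfrac i2)PQ_{s_*}P\big]\mathcal M^{-1}.$$

For bounded $\tau$, Eq. (2) gives the blocks

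$$\mathcal M_{++}=\frac i{2L}(\sigma\cdot p+\chi_\Omega\tau_+)+O(L^{-2}),\qquad \mathcal M_{\pm\mp}=O(L^{-1}),\qquad \mathcal M_{--}=2+O(L^{-1}).$$

Take the Schur complement. Up to a constant factor, $\det\mathcal M$ is $\det(\sigma\cdot p+\chi_\Omega\tau_+)+O(1/L)$. Where this is bounded away from zero,

$$P_+G_LP_+=\Phi(\tau_+)+O(1/L),\qquad \Phi(\tau)=(1-\mathcal C\tau)(\sigma\cdot p+\chi_\Omega\tau)^{-1}.\tag{22}$$

The continuum operator has the same factorisation:

$$\sigma\cdot p+B=\big[\sigma\cdot p+\chi_\Omega B(1+\mathcal CB)^{-1}\big](1+\mathcal CB).\tag{23}$$

At $B=B_t$ its left side is $H-Z_Vz$. Hence $\Phi(\tau_t)=P_+\mathcal GP_+$. Also, the zeros of $\det(\sigma\cdot p+\chi_\Omega\tau_t(z))$ are the eigenvalues of $H/Z_V$, with their multiplicities. Differentiating in $B$ shows that $\Phi'(\tau_t)$ maps the second limit in Eq. (21) to $-P_+\mathcal G\xi\mathcal GP_+$.

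For $\operatorname{Im}z>0$, unitarity of $T$ bounds $G_L(z)$ deterministically. Equations (20) and (22) therefore give

$$P_+G_LP_+=\Phi(\mathbb E\tau_+)+\Phi'(\mathbb E\tau_+)[\tau_+-\mathbb E\tau_+]+\mathcal R,\qquad \mathbb E\|\mathcal R\|_{\rm op}\le c(\lambda^2+1/L).$$

This estimate includes the complement of the good event and the event that $\tau$ is far from its mean. With Eq. (21), it proves parts (a) and (c).

For part (b), the determinants converge uniformly on discs, in probability, so Rouché's theorem gives the count of levels. The residue of $G_L$ at a simple level is $-|\psi_L\rangle\langle\psi_L|$, and that of $\mathcal G$ is $-|\Psi\rangle\langle\Psi|/Z_V$. Integrating Eq. (22) around a small circle gives the first limit.

For the second, replace $V$ by $V+a\varphi$, with $a$ in a small complex disc. The preceding estimates hold uniformly in $(z,a)$, again by Cauchy's formula. The level is holomorphic in $a$ and converges uniformly, so its derivative at $a=0$ converges. By first-order perturbation theory, this derivative is $\sum_r\varphi(r/L)|\psi_L(r)|^2$ for the network and $\int\varphi|\Psi|^2$ for $H/Z_V$. The theorem is proved.

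## VII. Summary

We have extended the mapping from the network model to Dirac fermions from smooth to independent disorder, on length scales exponentially large in $1/\lambda^2$. The limit depends on the distributions only through their variances. Its parameters, and the white noise that governs its fluctuations, are given exactly by the one-loop equations. The proof rests on the lattice symmetries, which remove the relevant terms, and on the recursion (14), which controls the expansion to order $\ln L$.

The constant $t_0$ is small. When $v_\phi>0$, the inequality $\pi g_V'\ge g_V^2$ makes the solution of Eq. (4) diverge at a finite $t$, so this description cannot extend beyond lengths $\exp(\mathrm{const}/\lambda^2)$. We have not shown that it holds all the way to the divergence. Nor does the theorem cover phases uniform on the whole circle, or decide whether the two models share their critical exponents at strong disorder.
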